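\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\A{\mathbb A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cW{\mathcal W}
\def\cX{\mathcal X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\gr}{gr}
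\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Conical degenerations and multiplicities of Lagrangian fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that integrable systems with a scaling action serve as local models for general Lagrangian fibrations.
To every fiber of a Lagrangian fibration we attach canonical rational weights on the base, and we construct a $\mathbb G_m$-equivariant degeneration of the fibration with these weights.
The only obstruction to the limit being a smooth integrable system is a polynomial of weighted degree two.
When it vanishes, the limit is unique, and the original fiber has a Bia\l{}ynicki-Birula paving, has pure cohomology, and obeys the Hausel--Hitchin multiplicity formula.
For every fiber, the product of the weights bounds the multiplicities of its components.
In dimensions $4$ and $6$ we obtain the optimal bounds $72$ and $1296$, which are attained by Hilbert schemes of points.
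\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
In this paper, a \emph{Lagrangian fibration} is a projective surjective morphism $f:X\to B$ with connected fibers between smooth quasi-projective complex varieties of dimensions $2n$ and $n$, together with an algebraic symplectic form $\sigma$ on $X$ which vanishes on the general fiber.
Put $\T=\mathbb G_m$.
Following Minets--\v Zivanovi\'c~\cite{MZ}, we call a Lagrangian fibration $\theta:\cM\to\A$ an \emph{integrable system} of weight $k>0$ if it is $\T$-equivariant, the symplectic form has weight $k$, and $\A$ is a vector space with positive weights $e_1,\dots,e_n$.
Hitchin systems are the basic examples.

The action gives good control of the \emph{core} $\theta^{-1}(0)$.
The core is paved by the repelling cells $W^-_F$ of the fixed components $F\subset\cM^\T$, and its irreducible components are the closures of the $n$-dimensional cells; write $m_F$ for their multiplicities.
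One calls $F$ \emph{very stable} if the upward flow $W_p^+$ of some $p\in F$ meets the core only at $p$.
In this case
\begin{equation}\label{eq:HH}
m_F=\frac{e_1\cdots e_n}{a_1\cdots a_n},
\end{equation}
where the $a_i$ are the positive tangent weights at $p$.
This is due to Hausel--Hitchin~\cite{HH} for Higgs bundles, and to~\cite{MZ} in general.
The latter paper also computes all multiplicities for Hilbert schemes of points on two-dimensional integrable systems; the largest one is $6^nn!$.

Much less is known without a $\T$-action.
Kodaira's classification was extended by Matsushita~\cite{Ma01} and Hwang--Oguiso~\cite{HO} to fibers over \emph{general} points of the discriminant.
For arbitrary fibers, there are the group actions and the freeness theorem of de Cataldo--Kim--Schnell~\cite{dCKS}.
A link between the two settings was found by Donagi--Ein--Lazarsfeld~\cite{DEL}, who degenerated the Beauville--Mukai system to the Hitchin system.
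Their construction and its variants~\cite{dCMS,Fra,SS} start from a degeneration of a surface, and so are specific to moduli of sheaves.
We consider three questions.
\begin{enumerate}
\item[(i)] Does the base of a Lagrangian fibration carry natural weights at every point?
\item[(ii)] Which fibers degenerate to the core of an integrable system?
\item[(iii)] How large can the multiplicities of a fiber be?
\end{enumerate}

\subsection{Weights}
Fix an ample class on $X$ and a point $b\in B$.
The complement of the discriminant carries the special K\"ahler metric~\cite{Fre}.
Our first result says that its potential is weighted homogeneous in size near $b$, up to a logarithm.
We write $\varphi$ for Euler's function.

\begin{thmintro}\label{thmA}
There are local coordinates $u_1,\dots,u_n$ at $b$ and rational numbers $1\le\Delta_1\le\dots\le\Delta_n$, such that near $b$ the special K\"ahler metric has a potential $K$ satisfying
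\[
C^{-1}\rho^2\le K\le C\rho^2|\log\rho|,\qquad \rho=\max_i|u_i|^{1/\Delta_i}.
\]
The monomial valuation $w$ with $w(u_i)=\Delta_i$ is canonically attached to $(f,b)$.
For any coprime $d,q>0$, at most $2n/\varphi(d)$ of the $\Delta_i$ are integer multiples of $d/q$.
\end{thmintro}

We call the $\Delta_i$ the \emph{weights} of the fiber $X_b$.
For the core of an integrable system they are $e_i/k$.
When a scaling action is given in advance, they are known in physics as Coulomb branch dimensions, and their cyclotomic constraints were found in~\cite{CC,AM,A+}.
For explicit asymptotics of the metric on the rank two Hitchin base, see~\cite{HWX}.

\subsection{Conical degenerations}
Let $u_1,\dots,u_n$ be any local coordinates at $b$.
Shrink $B$ so that $u:B\to\C^n$ is \'etale and vanishes only at $b$.
For positive integers $e_i$, put $\A=\C^n$ and
\begin{equation}\label{eq:B}
\cB=\{(x,y,t)\in B\times\A\times\C:\ u_i(x)=t^{e_i}y_i\text{ for all }i\}.
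\end{equation}
The torus $\T$ scales $y_i$ with weight $e_i$ and $t$ with weight $-1$.
The locus $t\ne0$ is $B\times\C^*$, and the divisor $t=0$ is $\A$.

\begin{de}
A \emph{conical degeneration} of $f$ at $b$ is a $\T$-equivariant projective morphism $\Theta:\cX\to\cB$ extending $f\times\mathrm{id}:X\times\C^*\to B\times\C^*$, such that $t:\cX\to\C$ is smooth, and $t^{-k}\sigma$ extends to a relative symplectic form for some $k>0$.
\end{de}

The fiber $\theta:\cM\to\A$ over $t=0$ is then an integrable system of weight $k$.
In Section~\ref{ssec:beta} we construct from the periods of $f$ a polynomial $\beta\in\gr_w\cO_{B,b}=\C[y_1,\dots,y_n]$, homogeneous of degree $2$ for the grading $\deg y_i=\Delta_i$.
Our main theorem answers question~(ii).

\begin{thmintro}\label{thmB}
Let $u_i,\Delta_i$ be as in Theorem~\ref{thmA}.
For a suitable $k$ and $e_i=k\Delta_i$, the map $f\times\mathrm{id}$ extends to a $\T$-equivariant projective morphism $\Theta:\cX\to\cB$ with the following properties.
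The divisor $\cM=\{t=0\}$ is reduced, each of its components dominates $\A$, and $(\cX,\cM)$ is dlt.
Away from the intersections of these components, $t$ is smooth and $t^{-k}\sigma$ is a relative symplectic form.
Moreover, the following are equivalent:
\begin{enumerate}
\item $\beta=0$;
\item $\cM$ is irreducible;
\item $f$ admits a conical degeneration at $b$.
\end{enumerate}
They hold whenever no weight equals $1$ or $2$.
The conical degeneration is unique up to base changes $t\mapsto t^r$.
\end{thmintro}

For $n=1$, the Kodaira types $I_m$, $II$, $III$, $IV$, $I_m^*$, $IV^*$, $III^*$, $II^*$ have weights $1$, $\frac65$, $\frac43$, $\frac32$, $2$, $3$, $4$, $6$.
One has $\beta\ne0$ exactly for $I_m$ and $I_m^*$ with $m\ge1$, and the other types degenerate to the surfaces of~\cite[\S2.1]{MZ}.
In general, Theorem~\ref{thmB} is a geometric form of the expectation that an $\mathcal N=2$ theory becomes conformal in the infrared, up to logarithmically running gauge couplings.
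It is also an analogue, for fibers, of Kaledin's conjecture that symplectic singularities are conical~\cite{NO,XZG}.

The degeneration transfers the structure of the core to the fiber itself, although $X$ has no $\T$-action.

\begin{thmintro}\label{thmC}
Assume $\beta=0$, and let $\theta:\cM\to\A$ be the limiting integrable system.
\begin{enumerate}
\item The fiber $X_b$ has a neighborhood diffeomorphic to $\cM$.
\item There is a paving $X_b^{\mathrm{red}}=\bigsqcup_F Z_F$ indexed by the components of $\cM^\T$, where $Z_F$ is an affine space bundle over $F$ of the same dimension as $W_F^-$. In particular, $H^j(X_b,\Q)$ is pure of weight $j$.
\item The components of $X_b$ are the closures of the $n$-dimensional $Z_F$. The multiplicity of $\overline{Z_F}$ is at most $m_F$, and is given by~\eqref{eq:HH} if $F$ is very stable.
\end{enumerate}
\end{thmintro}

\subsection{Multiplicities}
Our result on question~(iii) makes no assumption on $\beta$.

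\begin{thmintro}\label{thmD}
The multiplicity $m$ of any component of $X_b$ satisfies
\[
m\le\Delta_1\cdots\Delta_n\le(14n)^n.
\]
For $n\le3$ we have $m\le 6^nn!$, and this bound is optimal.
\end{thmintro}

By~\eqref{eq:HH}, the first inequality is an equality for the bottom component of an integrable system of weight $1$.
Thus this component always has the largest multiplicity, even though multiplicity need not be monotone along $\T$-orbits~\cite[\S5.1]{MZ}.
Since $6^nn!\ge(2n)^n$, Hilbert schemes are extremal in all dimensions up to an exponential factor.
We do not determine the exact maximum for $n\ge4$.

\subsection{Organization}
In Section~\ref{sec:weights} we prove Theorem~\ref{thmA}.
A volume estimate produces a divisor over $b$ along which the periods are nondegenerate, and a vanishing theorem lifts its radial vector field to $B$.
The idea of lifting a radial field is borrowed from Liu~\cite{Liu}.
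In Section~\ref{sec:deg} we prove Theorems~\ref{thmB} and~\ref{thmC}.
We construct $\cX$ by the minimal model program, in the spirit of~\cite{KLSV,Sa}, and obtain smoothness by Moser's trick.
Section~\ref{sec:mult} treats multiplicities.
Our conventions for singularities of pairs follow~\cite{KM}.

\section{Weights of a fiber}\label{sec:weights}
In this section we study the periods of $f$ near $b$. We may assume that $B$ is affine.

\subsection{Hodge-theoretic prerequisites}\label{ssec:prereq}
By~\cite{Ma00}, the map $f$ is flat, and $\sigma$ pulls back to zero on any smooth variety mapping to a fiber.
Computing $H^*(X_b,\C)$ by forms on a smooth proper hypercover, we see that the class of $\sigma$ vanishes on $X_b$.
Hence it vanishes on the preimage of a small analytic neighborhood of $b$.

Let $B^\circ$ be the complement of a divisor containing $b$ and the discriminant.
On $B^\circ$ we have the flat bundle $(\cH,\nabla)$ with fibers $H^1(X_u,\C)$, and its Hodge subbundle $\cF$.
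Choose a K\"ahler form $\eta$ in the ample class, and put $Q(x,y)=\int_{X_u}x\wedge y\wedge\eta^{n-1}$ and $h(x,y)=iQ(x,\bar y)$.
Contraction with $\sigma$ gives an isomorphism $\iota:T_{B^\circ}\to\cF$, which is closed as an $\cH$-valued $1$-form.
The special K\"ahler metric is $\|v\|^2=h(\iota v,\iota v)$.
Since $\cF$ is Griffiths semipositive, $\log\|\xi\|$ is plurisubharmonic for every holomorphic $1$-form $\xi$.

A \emph{model} is a projective morphism $\pi:Y\to B$ from a smooth variety with an action of a finite group $G$, such that $\pi$ is an \'etale $G$-cover over $B^\circ$, the set $D=\pi^{-1}(B\setminus B^\circ)$ is an snc divisor with unipotent local monodromies, and $\pi^{-1}(b)$ is a union of components of $D$.
We call these components \emph{vertical}.
Models are obtained by resolving the level $3$ cover, and any two are dominated by a third.
We keep the notation $\cF\subset\cH$ for the canonical extensions to $Y$.

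We use the following standard facts~\cite{Schm,St}.
Near a point where $D=\{z_1\cdots z_r=0\}$, there is a frame of $\cH$ in which
\[
\nabla=d+\sum_j N_j\frac{dz_j}{z_j},\qquad h=h_0+\sum_j h_j\log|z_j|^{-1},
\]
with constant $N_j,h_0,h_j$.
Here $N_iN_j=0$, and for $j\ge1$ the form $h_j$ is positive semidefinite with kernel $\ker N_j$.
Put $W_0=\sum\im N_j$ and $W_1=\bigcap\ker N_j$.
At the given point, $\cF\cap W_0=0$, $\cF+W_1=\cH$, and $h_0$ is positive definite on $\cF\cap W_1$.
Thus the metric on $\cF$ is bounded below and grows at most logarithmically.
Along a stratum of $D$, the graded pieces of $W$ are polarized variations of Hodge structure.
Finally, for a semistable family over the generic point of a divisor, $\cF$ and $\det\cF$ are the direct images of the sheaves of relative logarithmic $1$-forms and $n$-forms.

\subsection{Periods}
\begin{lm}\label{lm:iota}
Let $Y$ be a model.
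\begin{enumerate}
\item The map $\iota$ extends to $T_Y(-\log D)\to\cF$. It vanishes along the vertical components, and $\iota(z_j\partial_{z_j})$ vanishes along $\{z_j=0\}$ for every $j$.
\item Regular $1$-forms on $B$ have locally bounded norm, and $\iota^{-1}$ extends to $\cF\to\pi^*T_B$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) can be checked at the generic point of a component $\{s=0\}$, after a ramified base change.
So we may use a semistable family mapping to $X$, on which $\sigma$ is a regular $2$-form.
Then $\iota$ is regular, and the contraction of $\sigma$ with $s\partial_s$ is divisible by $s$.
If the component is vertical, $\sigma$ restricts to zero on $\{s=0\}$, so it is divisible by $s$ as a logarithmic form.

For (2), let $g$ be a function on $B$, with Hamiltonian vector field $\xi_g$.
For $v\in T_uB^\circ$, the function $\iota(v)(\xi_g)$ on $X_u$ is the constant $\pm dg(v)$.
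As $f$ is proper, $\xi_g$ is bounded locally over $B$, so $|dg(v)|^2\le C|\iota(v)|_\eta^2$ pointwise.
Integrating over $X_u$ gives $|dg(v)|\le C'\|v\|$.
Hence $dg\circ\iota^{-1}$ sends sections of $\cF$ to functions of at most logarithmic growth, and these are regular.
\end{proof}

\begin{lm}
Near $\pi^{-1}(b)$ there is a unique holomorphic section $a$ of $\cH$ which vanishes on $\pi^{-1}(b)$ and satisfies $\nabla a=\iota$.
It has no other zeros nearby.
\end{lm}
\begin{proof}
Locally, let $s$ be a reduced equation of $\pi^{-1}(b)$, divisible by $z_1$.
The operator $z_1\partial_{z_1}+N_1$ is invertible on $s\cH$.
Applying its inverse to $\iota(z_1\partial_{z_1})$ gives the only possible $a$, and $\nabla a=\iota$ because $\iota$ is closed.
The local solutions glue by uniqueness.

Suppose $a$ vanishes along an arc starting on $\pi^{-1}(b)$.
At a general point of the arc, its tangent vector lifts to some $v\in T_Y(-\log D)$, and $\iota(v)=\nabla_va=0$.
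Lemma~\ref{lm:iota}(2) gives $d\pi(v)=0$, so the arc lies in $\pi^{-1}(b)$.
\end{proof}

By uniqueness, $a$ is $G$-invariant and compatible with change of model.
After blowing up inside $\pi^{-1}(b)$, we may and will assume that $a$ vanishes along a divisor $A=\sum\alpha_EE$ with support $\pi^{-1}(b)$.
That is, locally $a=z^Aa'$ with $a'$ nowhere zero.
Then $\iota$ takes values in $\cF(-A)$.
On a vertical component $E=\{s=0\}$ we have
\begin{equation}\label{eq:res}
z^{-A}\iota(s\partial_s)|_E=(\alpha_E+N_E)a',
\end{equation}
which is a nowhere vanishing section of $\cF|_E$.
In particular, $a'\in\cF$ at all points of $\pi^{-1}(b)$ where $a'\in W_1$.

\begin{lm}\label{lm:nef}
The divisor $-A$ is $\pi$-nef.
\end{lm}
\begin{proof}
Let $C$ be the normalization of a curve in $\pi^{-1}(b)$, and let $W$ be the weight filtration of the stratum containing its generic point.
If $a'$ does not lie in $W_1$ along $C$, then $\cO(A)|_C$ maps nontrivially to the unitary flat bundle $\cH/W_1$, so $A\cdot C\le0$.
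Otherwise $a'$ lies in $\cF\cap W_1$.
It then generically spans a line subbundle of the Hodge bundle of $W_1/W_0$.
This line is killed by the Higgs field, as $\nabla a$ takes values in $\cF$.
By Griffiths' curvature formula, its Hodge metric is seminegative.
The metric has logarithmic growth at the punctures, so the line has degree $\le0$, and again $A\cdot C\le0$.
\end{proof}

Put $K=h(a,a)$.
Then $\omega=i\partial\bar\partial K$ is the special K\"ahler form.
Since $\partial K(v)=h(\iota v,a)$, the Hodge decomposition of $a$ gives
\begin{equation}\label{eq:grad}
\|\partial K\|^2=\|a^{1,0}\|^2\ge\|a^{1,0}\|^2-\|a^{0,1}\|^2=K.
\end{equation}

\begin{lm}\label{lm:K}
Near $\pi^{-1}(b)$, the function $K$ is continuous and plurisubharmonic, and
\[
C^{-1}|z^A|^2\le K\le C|z^A|^2\log|z^A|^{-1}.
\]
\end{lm}
\begin{proof}
We have $K/|z^A|^2=h_0(a')+\sum h_j(a')\log|z_j|^{-1}$.
At a point of $\pi^{-1}(b)$, either $\sum h_j(a')>0$, or $a'\in\cF\cap W_1$ and $h_0(a')>0$.
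In both cases $h_0(a')+M\sum h_j(a')>0$ for large $M$, which gives the lower bound nearby.
If $\{z_j=0\}$ is not vertical, then $N_ja'$ vanishes on it by Lemma~\ref{lm:iota}(1), so $h_j(a')=O(|z_j|^2)$.
This gives continuity and the upper bound.
Plurisubharmonicity extends across $D$ by continuity.
\end{proof}

\subsection{Nondegenerate divisors}
Let $R$ be the divisor of $\det\iota$.
It is supported on $D$, and
\[
\cO(R-D)\simeq\Omega^n_Y\otimes\det\cF,\qquad R\ge D,\qquad R\ge nA.
\]
We call a vertical component $E$ \emph{nondegenerate} if $\ord_ER=n\alpha_E$.
Equivalently, the map $\iota:T_Y(-\log D)\to\cF(-A)$ is an isomorphism at the generic point of $E$.

\begin{prop}\label{prop:nondeg}
Nondegenerate components exist, and they are pairwise disjoint.
\end{prop}
\begin{proof}
Let $\chi\ge0$ be a smooth nonincreasing function on $[0,\infty)$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$.
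For small $r$, put $V(r)=\int\chi(K/r)\,\omega^n$.
By Lemma~\ref{lm:K} and Bedford--Taylor theory~\cite{BT}, the measure $\omega^n$ has no mass on $D$, and we may integrate by parts.
Using~\eqref{eq:grad}, we get
\[
nV(r)\ge-\frac1r\int\chi'(K/r)\|\partial K\|^2\omega^n\ge-\frac1r\int\chi'(K/r)K\omega^n=rV'(r).
\]
So $V(r)/r^n$ is nonincreasing, and $V(r)\ge cr^n$ as $r\to0$, with $c>0$.

On the other hand, the density of $\omega^n$ is bounded by $|z^{R-D}|^2$ times powers of logarithms.
If no component is nondegenerate, then for small $\varepsilon>0$ the divisor $R-(n+\varepsilon)A$ has positive coefficient along every component of $D$.
By Lemma~\ref{lm:K}, the form $K^{-n-\varepsilon}\omega^n$ is then integrable.
This gives $V(r)=O(r^{n+\varepsilon})$, a contradiction.

Suppose two nondegenerate components $\{z_1=0\}$ and $\{z_2=0\}$ meet.
At a general point of the intersection, $z^{-A}\iota$ is an isomorphism.
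By~\eqref{eq:res}, it sends $z_1\partial_{z_1}/\alpha_1-z_2\partial_{z_2}/\alpha_2$ to $(N_1/\alpha_1-N_2/\alpha_2)a'\in\cF\cap W_0=0$, which is absurd.
\end{proof}

\subsection{The Euler field}
For a nondegenerate $E$, let $w_E$ be the restriction of $\ord_E/\alpha_E$ to $\C(B)$.

\begin{prop}\label{prop:w}
The valuation $w=w_E$ is independent of $E$ and of the model.
It is monomial in suitable local coordinates $u_i$ at $b$, with rational weights $\Delta_i=w(u_i)\ge1$.
\end{prop}
\begin{proof}
Let $E_0$ be the disjoint union of the nondegenerate components.
The divisor $P=R-nA-D+E_0$ is effective and contains no component of $E_0$.
Put $\cS=\cF(P-A)$, so that
\[
\cS(-E_0)\simeq\Omega^n_Y\otimes\det\cF\otimes\cF\otimes\cO(-(n+1)A).
\]
We claim that $H^1(Y,\cS(-E_0))=0$.
Let $g:V\to Y$ be a projective resolution of the main component of $X\times_BX\times_BY$.
By~\cite[Th.~2.6]{Ko}, the sheaves $R^jg_*\omega_{V/Y}$ are the canonical extensions of the corresponding Hodge bundles.
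Thus $R^{n-1}g_*\omega_{V/Y}\simeq\bigwedge^{n+1}(\cF\oplus\cF)$, which has $\det\cF\otimes\cF$ as a direct summand.
The relative Koll\'ar vanishing theorem~\cite[Th.~5.7.3]{Fu} says that $R^i\pi_*(R^jg_*\omega_V\otimes L)=0$ for $i>0$ if $L$ is $\pi$-nef and $\pi$-big.
It applies to $L=\cO(-(n+1)A)$ by Lemma~\ref{lm:nef}, since $\pi$ is generically finite.
As $B$ is affine, the claim follows.

The sections $\iota(s\partial_s)/\alpha_E$ define a $G$-invariant section of $\cS|_{E_0}$.
Lift it to a $G$-invariant section of $\cS$ and apply $\iota^{-1}$.
We obtain a vector field $\cE$ on $B^\circ$ such that
\begin{equation}\label{eq:euler}
\cE\equiv s\partial_s/\alpha_E \pmod{s\,T_Y(-\log D)}
\end{equation}
at the generic point of every nondegenerate $E$.

The field $\cE$ is regular on $B$.
For $n=1$, regularity at $b$ follows from~\eqref{eq:euler}.
Any other prime divisor in $B\setminus B^\circ$ is dominated by a non-vertical component of $D$, with some ramification index $r$.
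Along it, the composition $T_Y(-\log D)\to\cF\to\pi^*T_B$ has determinant of order $r$, so $R$ has coefficient at most $r$.
Hence $\cE$ has a pole of order at most $r-1$ as a section of $\pi^*T_B$, and so has no pole on $B$.

By~\eqref{eq:euler}, $\cE$ preserves the filtration of $\widehat\cO_{B,b}$ defined by $w_E$, and acts on the graded piece of degree $c$ as multiplication by $c$.
Here $w_E$ extends to the completion by Izumi's inequality.
The semisimple part $\cE_s$ of $\cE$, computed on finite-dimensional quotients, is a derivation with the same property.
Therefore every eigenvector of $\cE_s$ with eigenvalue $c$ has valuation $c$.
Choose formal coordinates $\hat u_i$ with $\cE_s\hat u_i=\Delta_i\hat u_i$.
Weighted homogeneous polynomials in the $\hat u_i$ are eigenvectors, so $w_E$ is the monomial valuation with weights $\Delta_i$.
This description does not involve $E$.
Independence of the model follows by passing to a common one.
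We obtain $u_i$ by approximating $\hat u_i$ to high order.

Finally, at the generic point of $E$ the form $du_i$ has order exactly $\Delta_i\alpha_E$ in $\Omega^1_Y(\log D)\simeq\cF^\vee(A)$.
So it has order $(\Delta_i-1)\alpha_E$ in $\cF^\vee$, and Lemma~\ref{lm:iota}(2) gives $\Delta_i\ge1$.
\end{proof}

Thus the nondegenerate components form the single $G$-orbit of divisors lying over $w$.
From now on, $k$ is a positive integer with $e_i=k\Delta_i\in\Z$, and $\cB$ is given by~\eqref{eq:B}.

\begin{prop}\label{prop:rho}
Near $\pi^{-1}(b)$ we have $\|du_i\|\le C\rho^{\Delta_i-1}$, and $|z^A|$ is comparable to $\rho$.
\end{prop}
\begin{proof}
We may assume that $Y$ dominates the weighted blow-up $B_w$ of $B$.
Then $\rho$ is comparable to $|z^{A'}|$ for a $\Q$-divisor $A'$ pulled back from $B_w$.
The divisor $A-A'$ is exceptional over $B_w$, and its negative is nef over $B_w$ by Lemma~\ref{lm:nef}.
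The negativity lemma gives $A\ge A'$.

The function $\log\|du_i\|-(e_i-k)\log|t|$ is plurisubharmonic on $\cB$ outside a divisor.
It is locally bounded above on $\{t\ne0\}$ by Lemma~\ref{lm:iota}(2), and near a general point of $\A$ by the last paragraph of the previous proof.
Plurisubharmonic functions extend across analytic sets of codimension two, so it is locally bounded above everywhere.
Taking $|t|^k=\rho$ gives the first claim.

Now let $\{s=0\}$ be a vertical component, with coefficients $\alpha,\alpha'$ in $A,A'$.
Choose $i$ such that $u_i$ has order $\Delta_i\alpha'$ along it.
The inequality $|s\partial_su_i|\le\|du_i\|\,\|s\partial_s\|$ gives $\Delta_i\alpha'\ge(\Delta_i-1)\alpha'+\alpha$.
Hence $A'\ge A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{lm:K} and Propositions~\ref{prop:w} and~\ref{prop:rho}, only the last assertion remains.
Put $x=d/q$, and suppose $I=\{i:\Delta_i\in x\Z\}$ is nonempty.
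For $M\gg0$ and general $c\in\C^n$, consider the arcs
\[
u_i=c_is^{\Delta_i/x}\quad(i\in I),\qquad u_j=c_js^M\quad(j\notin I).
\]
They lie in $B^\circ$ for small $s\neq0$, and $\rho$ is comparable to $|s|^{1/x}$ on them.
After extracting a root of $s$, this family of arcs lifts to $Y$.
By Proposition~\ref{prop:rho}, the sections $s^{-1/x}\iota(\partial_{c_i})$ of $\cF$ and $s^{(1-\Delta_i)/x}du_i$ of $\cF^\vee$, for $i\in I$, are regular.
Their pairing matrix is the identity, so the former are linearly independent at $s=0$.
The deck transformation multiplies them by a primitive $d$-th root of unity.
On the central fiber of $\cH$ it acts, up to inversion, as the semisimple part of the monodromy of the arc.
The latter has an integral characteristic polynomial of degree $2n$, so $|I|\varphi(d)\le2n$.
\end{proof}

\subsection{The obstruction}\label{ssec:beta}
The $1$-form $Q(\iota,a)$ is holomorphic near $\pi^{-1}(b)$ by Lemma~\ref{lm:iota}(1).
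It is $G$-invariant, and it is closed because $\cF$ is isotropic.
So it equals $d\Phi$ for a holomorphic function $\Phi$ near $b$ with $\Phi(b)=0$.
In Seiberg--Witten theory this is the function in Matone's relation~\cite{Mat}.
As $d\Phi$ is a section of $\Omega^1_Y(\log D)(-2A)$, we have $w(\Phi)\ge2$.
We define $\beta$ to be the class of $\Phi$ in $\gr^2_w\cO_{B,b}$.
Since all $\Delta_i\ge1$, this space is zero unless some weight is $1$ or $2$.

\begin{lm}\label{lm:beta}
Let $E$ be nondegenerate. Then $\beta=0$ if and only if $N_E=0$.
\end{lm}
\begin{proof}
We work at a general point of $E$, where $z^{-A}\iota$ maps onto $\cF$.
Thus $\beta=0$ if and only if $a'|_E$ lies in $\cF^\perp=\cF$.
By~\eqref{eq:res} and $\cF\cap W_0=0$, this means that $N_Ea'|_E=0$.
In that case $N_Ea$, and hence $N_E\iota=\nabla(N_Ea)$, vanishes along $A+E$.
So $N_E$ kills $\cF|_E$, and $N_E=0$ because $\cF+W_1=\cH$.
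The converse is clear.
\end{proof}

\section{Degenerations}\label{sec:deg}
In this section we degenerate the total space. We write $\sigma$ also for its pullback to $X\times\C^*$.

\subsection{Estimates for the symplectic form}
For a positive rational multiple $v$ of a divisorial valuation on $X$, let $\ld(v)$ be its log discrepancy.
This is the order of $\sigma^n$ as a logarithmic top form, so it can be computed after any finite field extension.

\begin{lm}\label{lm:ld}
If $v$ is centered in $X_b$, then $\ld(v)\ge n\min_iv(u_i)/\Delta_i$.
Equality holds for some $v$, and it implies that $v|_{\C(B)}$ is a multiple of $w$.
\end{lm}
\begin{proof}
Choose a model with a vertical component $E=\{s=0\}$ such that $v|_{\C(B)}$ is the restriction of $r\ord_E$.
We may assume that the family has a semistable model over the generic point of $E$.
There $\sigma^n$ is identified with a constant multiple of $\det\iota$.
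So it is $s^{\ord_ER}$ times a logarithmic top form on the semistable model which is not divisible by $s$.
Hence $\ld(v)\ge r\ord_ER$, with equality for some $v$ with the given restriction.
By Proposition~\ref{prop:rho},
\[
r\ord_ER\ge nr\alpha_E=n\min_iv(u_i)/\Delta_i,
\]
with equality exactly when $E$ is nondegenerate.
\end{proof}

\begin{lm}\label{lm:order}
Let $\Theta:\cX\to\cB$ be a proper extension of $f\times\mathrm{id}$ which is semistable over the generic point of $\A$.
Then $t^{-k}\sigma$ is a logarithmic $2$-form over that point.
\end{lm}
\begin{proof}
Let $j$ be maximal such that $t^{-j}\sigma$ is logarithmic over the generic point of $\A$, and suppose $j<k$.
The form $\sigma$ vanishes on the fibers of $\Theta$.
Its image in $\Omega^1_\cB(\log\A)\otimes\cF$ is the pullback of $\iota$, which is divisible by $t^k$ by Proposition~\ref{prop:rho}.
So modulo $t$, the form $t^{-j}\sigma$ is a nonzero section of $\Theta^*\Omega^2_\cB(\log\A)$.
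The special fiber is proper, reduced and geometrically connected.
Hence $t^{-j}\sigma\equiv\Theta^*\gamma$ modulo $t$, for a logarithmic form $\gamma$ which is not divisible by $t$.

Choose a smooth variety $T\to X$ which is proper and generically finite of degree $\delta>0$ over $B$.
The trace $\tau$ of $\sigma|_T$ is a regular $2$-form on $B$.
Over the generic point of $\A$, the normalization of $\cB$ in $T\times\C^*$ maps to $\cX$.
Pulling back the congruence and taking traces, we find $t^{-j}\tau\equiv\delta\gamma$ modulo $t$.
But $du_i=t^{e_i}(dy_i+e_iy_i\,dt/t)$ and $e_i\ge k$, so $\tau$ is divisible by $t^{2k}$.
This is a contradiction.
\end{proof}

\subsection{Rigidity}
The next lemma expresses the principle that a symplectic singularity cannot be smoothed while the symplectic form stays exact.
Related rigidity statements for Poisson deformations appear in~\cite{Na,NO}.

\begin{lm}\label{lm:rigid}
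Let $\cX\to\cB$ be a normal proper extension of $f\times\mathrm{id}$, with $\cM=\{t=0\}$ reduced.
Assume that $t^{-k}\sigma$ is logarithmic and relatively symplectic at the generic points of $\cM$.
Then wherever $(\cX,\cM)$ is plt, the map $t$ is smooth and $t^{-k}\sigma$ is relatively symplectic.
\end{lm}
\begin{proof}
Let $U$ be a small Stein neighborhood of a point of $\cM$ at which the pair is plt.
Then $U$ is Cohen--Macaulay, and $U_0=U\cap\cM$ is connected and normal, with rational singularities.
Let $U'\subset U$ be the smooth locus of $t$, and put $U'_0=U'\cap U_0$.
The complement of $U'$ has codimension at least $3$, so $H^1(U',\cO)=0$.
The assumptions on $t^{-k}\sigma$ hold on all of $U'$, as they can be checked in codimension one.

By Section~\ref{ssec:prereq}, the class of $\sigma$ vanishes on $U\setminus U_0$.
The kernel of $H^2(U',\C)\to H^2(U\setminus U_0,\C)$ is spanned by the class of the principal divisor $U_0'$, so it is zero.
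Hence $\sigma$ has zero class on $U'$.
Since $H^1(U',\cO)=0$, we get $\sigma=d\lambda$ for a holomorphic $1$-form $\lambda$ on $U'$.

The restriction of $\lambda$ to $U'_0$ is closed.
As $U_0$ has rational singularities, this restriction extends to a resolution of $U_0$~\cite[Cor.~1.8]{KS}, and the resolution has $H^1=0$ after shrinking $U$.
Subtracting an exact form, we may thus assume that $\lambda$ restricts to zero on $U_0'$.
In other words, $\lambda=t\mu$ with $\mu$ logarithmic.

Suppose that $\lambda=t^j\mu$ with $\mu$ logarithmic and $1\le j\le k$.
The residue of $\mu$ extends to $U_0$ by normality, and then to a function $g$ on $U$.
Subtracting $d(t^jg)/j$ from $\lambda$, we make $\mu$ holomorphic.
Now $t^{-j}\sigma=j\frac{dt}t\wedge\mu+d\mu$.
If $j<k$, the left side has no residue, so $\mu$ restricts to zero on $U_0'$, and we may increase $j$.
We arrive at $\sigma=d(t^k\mu)$ with $\mu$ holomorphic.

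The holomorphic $2$-form $d\mu$ restricts to the symplectic form on each fiber of $t$.
Its kernel is therefore spanned by a vector field $\xi$ with $\xi(t)=1$.
By normality, $\xi$ extends to $U$.
Its flow identifies $U$ locally with the product of $U_0$ and a disc.
As $U\setminus U_0$ is smooth, so is $U_0$.
\end{proof}

\subsection{Existence and uniqueness}
\begin{proof}[Proof of Theorem~\ref{thmB}]
\emph{Construction.}
By equivariant resolution and semistable reduction~\cite{KKMS}, after multiplying $k$ we obtain an equivariant projective extension $\cX'\to\cB$ of $f\times\mathrm{id}$, with $\cX'$ smooth and $\cX'_0=\{t=0\}$ a reduced snc divisor.
Consider
\[
\Omega=t^{-nk}\sigma^n\wedge dt/t
\]
as a rational section of $K_{\cX'}+\cX'_0$.
Its divisor $\Gamma=\sum c_SS$ is supported on $\cX'_0$.

Each component $S$ is $\T$-invariant.
So $\ord_S(\sum g_jt^j)=\min_j(v(g_j)+j)$, where $v$ is the restriction of $\ord_S$ to $\C(X)$; moreover $v$ is a multiple of a divisorial valuation, and $c_S=\ld(v)-nk$ (see~\cite[\S4]{BHJ}).
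Since the $y_i$ are regular, $v(u_i)\ge k\Delta_i$, and Lemma~\ref{lm:ld} gives $c_S\ge0$.
If $c_S=0$, then $v|_{\C(B)}=kw$, so $S$ dominates $\A$.

Take $v$ achieving equality in Lemma~\ref{lm:ld}, scaled so that $v|_{\C(B)}=kw$, and extend it by the same formula.
The extension is centered on $\cX'_0$, and $\Omega$ has logarithmic order zero along it.
Its center is therefore not contained in the support of $\Gamma$.
So some $c_S$ vanishes.

Thus $K_{\cX'}+\cX'_0\sim\Gamma\ge0$, where $\Gamma$ does not dominate $\cB$, and every prime divisor of $\cB$ is dominated by a prime divisor not contained in $\Gamma$.
Under these assumptions, the minimal model program over $\cB$ with ample scaling terminates and contracts $\Gamma$~\cite[Th.~1.8]{Bi}.
It is $\T$-equivariant since $\T$ is connected, and it changes nothing outside the support of $\Gamma$.
The output is a dlt pair $(\cX,\cM)$ on which $\Omega$ generates $K_\cX+\cM$, and all components of $\cM$ dominate $\A$.
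The pair is plt away from the intersections of these components.
Lemmas~\ref{lm:order} and~\ref{lm:rigid} now give the first part of the theorem, and the implication (2)$\Rightarrow$(3).

\emph{Proof of} (1)$\Rightarrow$(2).
Let $\nu$ be the relative form obtained by dividing $\Omega$ by $dy_1\wedge\dots\wedge dy_n\wedge dt/t$.
Up to a constant, its squared $L^2$-norm on a smooth fiber is the Gram determinant of the sections $t^{-k}\iota(\partial_{y_i})$.
If $\beta=0$, this is bounded near a general point of $\A$, by Lemma~\ref{lm:beta}.
Suppose $\cM$ is reducible.
Since the fibers are connected, two components meet over the generic point of $\A$.
At a general point of the intersection we have $t=z_1z_2$, and $\nu$ has a pole of the form $dz_1/z_1$.
So the squared norm grows at least like $\log|t|^{-1}$, a contradiction.

\emph{Proof of} (3)$\Rightarrow$(1).
Consider a conical degeneration, with arbitrary data $u_i,e_i,k$.
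By generic smoothness of $\cM\to\A$, the map $\Theta$ is smooth over a general point of $\A$.
There the variation of Hodge structure extends, and the sections $t^{-k}\iota(u_i\partial_{u_i})$ form a frame of $\cF$.
Let $v$ be the monomial valuation with $v(u_i)=e_i$, and choose a model with a component $E$ over $v$.
The fields $u_i\partial_{u_i}$ form a frame of $T_Y(-\log D)$ at the generic point of $E$.
Comparing with~\eqref{eq:res}, we see that $E$ is nondegenerate, $v=kw$, and $N_E=0$.
So $\beta=0$.

\emph{Uniqueness.}
By the last paragraph, the base $\cB$ of a conical degeneration is the spectrum of the extended Rees algebra of $kw$, and so depends only on $k$.
Let $\cX_1,\cX_2$ be conical degenerations with the same $k$.
Over the generic point of $\A$ both are smooth families of abelian varieties, so the birational map between them is an isomorphism there.
Hence it is an isomorphism in codimension one.

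Let $H_i$ be relatively ample on $\cX_i$.
If the transform $H_2'$ of $H_2$ on $\cX_1$ is ample, we are done.
Otherwise the segment from $H_1$ to $H'_2$ contains a class which is nef and big, but not ample.
As $K_{\cX_1}\sim0$, the base point free theorem gives a nontrivial contraction $\cX_1\to\overline\cX$ over $\cB$.
It is an isomorphism over $t\ne0$ and over the generic point of $\A$, where both divisors are ample.
So it is small and crepant, and $(\overline\cX,\{t=0\})$ is plt.
By Lemmas~\ref{lm:order} and~\ref{lm:rigid}, $\overline\cX$ is smooth.
But a small projective morphism onto a smooth variety is an isomorphism, a contradiction.
\end{proof}

\begin{rmk}
An integrable system has the constant conical degeneration $\cM\times\C$, which maps to $\cM$ by $(m,t)\mapsto t\cdot m$ for $t\neq 0$.
The proof above shows that its core has weights $e_i/k$.
\end{rmk}

\subsection{Flows}
\begin{proof}[Proof of Theorem~\ref{thmC}]
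(1) Put $\psi=\sum|y_i|^{2M/e_i}$, with $M$ divisible by all $e_i$.
By homogeneity, $1$ is a regular value of $\psi$ on $\cM$, and $\cM$ is diffeomorphic to its subset $\{\psi<1\}$.
Now apply Ehresmann's theorem to the family $\{\psi\le1\}\subset\cX$ near $t=0$.

(2) The fixed locus of $\cX$ is $\cM^\T$.
By properness, a point $x\in\cX$ has a limit $\lim_{z\to\infty}z\cdot x$ exactly when $y(x)=0$.
So the locus $\{y=0\}$ is paved by the repelling cells $\cW_F$ of the smooth variety $\cX$.
Its fibers over $t=1$ and $t=0$ are $X_b$ and the core.
Locally over $F$, the cell $\cW_F$ is the product of $F$ with a $\T$-representation.
The function $t$ is homogeneous and has nonzero differential along $F$, so it can be taken as one of the coordinates.
Thus $\cW_F\to F\times\C$ is an affine space bundle.
Over $t=0$ it is $W_F^-$, and we let $Z_F$ be its part over $t=1$.
Since $F$ is smooth and projective, $H^j_c(Z_F)$ is pure of weight $j$.
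Purity of $H^j(X_b)$ follows from the long exact sequences of the paving.

(3) The first claim holds because $X_b$ has pure dimension $n$.
Let $m'_F$ be the multiplicity of $\overline{Z_F}$.
The map $\Theta$ is equidimensional, hence flat, so the cycle of $\{y=0\}$ is $\sum m'_F[\overline{\cW_F}]$.
Its intersection with $\{t=0\}$ is the cycle of the core.
This gives $m'_F\le m_F$, with equality if some point of $F$ lies in no other $\overline{\cW_{F'}}$.

Suppose a very stable point $p\in F$ is a limit of points of $\cW_{F'}$, with $F'\ne F$.
In a linearizing chart at $p$, these points have nonzero components of positive weight.
Act by $\T$ to give these components a fixed small norm, and pass to a convergent subsequence.
The limit is a point of $W_p^+\setminus\{p\}$ with $y=0$, contrary to very stability.
\end{proof}

\section{Multiplicities}\label{sec:mult}
In this section we prove Theorem~\ref{thmD}.

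\subsection{The general bound}
\begin{prop}\label{prop:mult}
Every component of $X_b$ has multiplicity $m\le\prod_i\Delta_i$.
\end{prop}
\begin{proof}
Near a general point of the component, choose coordinates $(x,z)$ such that $\sigma=\sum dx_j\wedge dz_j$ and $X_b=\{x=0\}$ as a set.
The map $(x,z)\mapsto(u,z)$ is finite of degree $m$.

Consider the arc $\gamma(s)=(c_is^{e_i})$ for general $c$.
By Proposition~\ref{prop:rho}, we have $\|s\partial_s\|\le C|s|^k\log|s|^{-1}$ along it.
For $z$ in a suitable small ball, each solution of $u(x,z)=\gamma(s)$ has a Puiseux expansion $x=x_0(z)s^\kappa+\cdots$, with $\kappa>0$ and holomorphic $x_0\not\equiv0$.
On the corresponding sheet of the fiber,
\[
\iota(s\partial_s)=\sum_js\frac{\partial x_j}{\partial s}\,dz_j=\kappa s^\kappa\sum_jx_{0,j}(z)\,dz_j+\cdots.
\]
The $L^2$-norm of this form over the sheet is at least a positive multiple of $|s|^\kappa$.
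Hence $\kappa\ge k$.

The $r$-th elementary symmetric function of the $m$ values of $x_j$ is holomorphic in $(u,z)$.
We have shown that it vanishes to order at least $rk$ along $\gamma$, for $z$ in a ball and hence for all $z$.
As $c$ is general, its valuation $w$ is at least $r$, so it is $O(\rho^r)$.
It follows that $|x|\le C\rho$ on the slice $z=0$.
So for divisible $M$, the ideal $(x_1,\dots,x_n)^M$ is integral over $(u_1^{M/\Delta_1},\dots,u_n^{M/\Delta_n})$.
Comparing Hilbert--Samuel multiplicities, we get $m\prod_i(M/\Delta_i)\le M^n$.
\end{proof}

\begin{prop}\label{prop:growth}
We have $\prod_i\Delta_i\le(14n)^n$.
\end{prop}
\begin{proof}
Write $\Delta_i=d_i/q_i$ in lowest terms, and let $p$ run over primes.
For $q\ge1$,
\[
\prod_{p\le2q^2+1}\frac p{p-1}\le2\prod_{j=1}^{q^2}\frac{2j+1}{2j}\le3q,
\]
because $\frac{2j+1}{2j}\le\sqrt{j/(j-1)}$ for $j\ge2$.
As $\varphi(d_i)\le2n$, we get $\Delta_i\le6n\prod\frac p{p-1}$, where the product is over the primes $p>2q_i^2+1$ dividing $d_i$.
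By Theorem~\ref{thmA}, at most $2n/(p-1)$ indices satisfy $q_i=q$ and $p\mid d_i$.
Therefore
\[
\sum_i\log\frac{\Delta_i}{6n}\le\sum_{q\ge1}\ \sum_{p>2q^2+1}\frac{2n}{(p-1)^2}\le\sum_{q\ge1}\frac n{2q^2}=\frac{\pi^2n}{12},
\]
and $6\exp(\pi^2/12)<14$.
\end{proof}

\subsection{Low dimensions}
For sharp bounds we pass to the limiting integrable system.
The next constraint is a version of those derived for scale-invariant geometries in~\cite{A+}.

\begin{lm}\label{lm:cover}
Assume that $\beta=0$ and that some weight $\Delta_j=d$ is an integer.
Then every unit modulo $d$ is congruent to $\pm(\Delta_i-1)$ for some $i$.
\end{lm}
\begin{proof}
The element $\zeta=\exp(2\pi i/e_j)\in\T$ fixes a point $y\ne0$ on the $j$-th axis of $\A$, and so acts on $\cM_y$.
Let $\lambda$ be the contraction of the symplectic form with the generator of the action.
Since $d\lambda$ is a multiple of the symplectic form, $\lambda$ defines a class in $H^1(\cM_y,\C)$ via a hypercover, as in Section~\ref{ssec:prereq}.
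The generator is not tangent to the Lagrangian $\cM_y$, because $y\neq0$.
So $\lambda$ is a nonzero holomorphic form on a resolution of any component, and its class is nonzero.
It has eigenvalue $\zeta^k=\exp(2\pi i/d)$.

By rationality, all primitive $d$-th roots of unity are eigenvalues of $\zeta$ on $H^1(\cM_y,\C)$.
The Hodge types in this group are $(0,0)$, $(0,1)$ and $(1,0)$, so each eigenvalue or its inverse occurs in $\gr_F^0$.
The latter is a quotient of $H^1(\cM_y,\cO)$.
By Matsushita's theorem~\cite{Ma05,Schn}, the sheaves $R^l\theta_*\cO$ are locally free, and contracting Hamiltonian vector fields with an ample class identifies $\Omega^1_\A$ with $R^1\theta_*\cO$.
Thus the eigenvalues on $H^1(\cM_y,\cO)$ are $\zeta^{e_i-k}=\exp(2\pi i(\Delta_i-1)/d)$.
\end{proof}

\begin{lm}\label{lm:812}
For $n=2$, the weights cannot be $(8,12)$.
\end{lm}
\begin{proof}
Suppose they are, and let $\theta:\cM\to\A$ be the limit given by Theorem~\ref{thmB}.
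The element $\exp(2\pi i/4k)$ acts trivially on $\A$, and multiplies the $1$-forms on smooth fibers by $i$.
So these fibers are isomorphic to $J=\C^2/\Z[i]^2$, and $\theta$ is generically a fiber bundle with finite monodromy group $G\subset J[1-i]\rtimes GL_2(\Z[i])$.
Let $G_0$ be its linear part, and let $V\to V_0\to\A$ be the normal Galois covers with groups $G$ and $G_0$.
Then $\cM$ is birational over $\A$ to $\cM'=(J\times V)/G$.

The period $a$ of $\theta$ is a homogeneous $G_0$-equivariant map $V_0\to\C^2$ of weight $k$.
It is finite by Theorem~\ref{thmA}, and comparing Hilbert series shows that its degree is $|G_0|/96$.
A finite subgroup of $GL_2(\Q(i))$ contains at most $4$ scalars, and its projective image has order at most $24$.
Hence $|G_0|=96$ and $V_0=\C^2$.
So $G_0$ is a reflection group over $\Q(i)$ with degrees $8$ and $12$.
This is the Shephard--Todd group $G_8$, in which every mirror has stabilizer of order $4$.

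We claim that $V\to V_0$ is unramified.
Let $g\in G$ generate the inertia group of a divisor in $V$.
If its linear part $r$ is nontrivial, then $r$ has order $4$.
As $1+r+r^2+r^3$ kills $J[1-i]\simeq\mathbb F_2^2$, the element $g$ also has order $4$.
If $r$ is trivial, the special K\"ahler metric is smooth at a general point of the image of the divisor in $\A$.
The weights there are $(1,1)$, so $\theta$ has an \'etale-local section by Proposition~\ref{prop:mult}.
This section gives a fixed point of the translation $g$ on $J$, whence $g=1$.
The claim follows by purity of the branch locus.

Thus $V=\C^2$ and $G\simeq G_8$, and $\cM'$ is a symplectic orbifold.
By~\cite{BCHM}, a $\Q$-factorial terminalization of $\cM'$ is obtained from $\cM$ by flops over $\A$.
Flops of smooth symplectic fourfolds are Mukai flops~\cite{WW}, so this terminalization is smooth.
Hence for every $x\in J$, the singularity $T^*\C^2/G_x$ has a projective crepant resolution.
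By~\cite{Ve,Be}, $G_x$ is then a reflection group whose irreducible factors are symmetric groups, groups $G(m,1,l)$, or $G_4$.
As its reflections have order $2$ or $4$, its order is $6$ or a power of $2$.
But $G$ acts on the four-element set $J[1-i]$, so some $G_x$ has order $96$, $48$ or $24$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
The general inequalities are Propositions~\ref{prop:mult} and~\ref{prop:growth}.
The value $6^nn!$ is attained by the bottom component of $\Hilb^nS_{\Z/6}$, where $S_{\Z/6}$ is the surface with core of type $II^*$~\cite[Th.~B]{MZ}.
It remains to show that $\prod\Delta_i\le6^nn!$ for $n\le3$.
For $n=1$ this follows from Theorem~\ref{thmA}.

Let $n=2$, and suppose that $\Delta_1\Delta_2>72$.
By Theorem~\ref{thmA}, the weights are distinct elements of $\{8,10,12\}$; in particular $\beta=0$.
Lemma~\ref{lm:cover} excludes $(8,10)$ with $d=8$, and $(10,12)$ with $d=10$.
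Lemma~\ref{lm:812} excludes $(8,12)$.

Let $n=3$, and suppose that $\Delta_1\Delta_2\Delta_3>1296$.
The numerators of the weights lie in $\{1,\dots,10,12,14,18\}$.
So all weights exceed $4$, whence $\beta=0$, and $\Delta_3\in\{12,14,18\}$.
\begin{itemize}
\item If $\Delta_3=18$, Lemma~\ref{lm:cover} shows that one of the other weights is $6$ or $14$, and one is $8$ or $12$. The size of the product forces $14$. Then the unit $5$ modulo $14$ is missed.
\item If $\Delta_3=14$, one of the other weights is $4$ or $12$, and one is $6$ or $10$. The size of the product forces $(10,12,14)$. Then the unit $5$ modulo $12$ is missed.
\item If $\Delta_3=12$, this weight occurs only once by Theorem~\ref{thmA}. The product is then at most $1200$.
\end{itemize}
Each case is contradictory.
\end{proof}

\subsection{A conjecture}
We expect Hilbert schemes to be extremal in every dimension.

\begin{con}
For every fiber of a Lagrangian fibration of dimension $2n$, we have $\Delta_1\cdots\Delta_n\le6^nn!$.
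\end{con}

A proof will have to use the smoothness of $X$ at special points, as Lemma~\ref{lm:812} does.
Indeed, the orbifold $(J\times\C^2)/G_8$ has a fiber of multiplicity $96$.

\end{document}
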